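\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calU}{\mathcal U}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calN}{\mathcal N}
\newcommand{\bdone}{\mathbf 1}
\newcommand{\bdf}{\mathbf f}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frn}{\mathfrak n}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
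\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Jost functions for operator-valued potentials]{Jost functions and absolutely continuous spectrum for operator-valued potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study half-line Schr\"odinger operators whose potential takes values in the self-adjoint operators on an infinite-dimensional Hilbert space. We show that the Deift--Killip theorem fails for them: the absolutely continuous spectrum can be empty although $\|V(\cdot)\|\in L^p$ for every $p>1$.

We also find the condition that replaces it. For a nonincreasing function $v$, the bound $\|V(r)\|\le v(r)$ guarantees absolutely continuous spectrum if and only if $\int_0^\infty r\,v(r)^3\,dr<\infty$.
\end{abstract}

\maketitle

\section{Motivation}

This paper determines how fast an operator-valued potential must decay in order to preserve the absolutely continuous (a.c.) spectrum. Let $\calH$ be a separable Hilbert space. We consider
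\[
H_V=-\frac{d^2}{dr^2}+V(r)\quad\text{on } L^2([0,\infty);\calH),
\]
with the Dirichlet condition at $0$, where each $V(r)$ is a bounded self-adjoint operator on $\calH$. The associated equation is
\begin{equation}\label{schr}
-\psi''+V\psi=k^2\psi .
\end{equation}

For $\calH=\bbC$, Deift and Killip \cite{DK} proved that the a.c.\ spectrum fills $(0,\infty)$ whenever $V\in L^2$. The exponent $2$ is optimal \cite{KLS}. Molchanov and Vainberg \cite{MV} extended the theorem to finite matrices. The sum rules behind such results contain $\tr V^2$, so in infinite dimension they lead to Hilbert--Schmidt hypotheses; see \cite{Mis} for block Jacobi matrices. Those hypotheses exclude, for example, multiplication by a function on a sphere. This leaves the following problem.

\begin{quote}
\emph{Let $\dim\calH=\infty$. Does $\int_0^\infty\|V(r)\|^2dr<\infty$ imply that the a.c.\ spectrum of $H_V$ fills $(0,\infty)$? If not, which decay of $\|V(r)\|$ does?}
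\end{quote}

The problem has been studied by Denisov as a model for Simon's multidimensional $L^2$ conjecture \cite{Sim,Dsurvey}. In \cite{Dpencil} he obtained a positive answer for $H_{tV}$ for almost every coupling constant $t$. For a fixed coupling, the best result known to us is \cite{Dgreen}, which assumes $\|V(r)\|\le C(1+r)^{-\gamma}$ with $\gamma>2/3$. (We quote these two results from memory and only for comparison. No proof below depends on them.) Simon's conjecture itself was recently disproved by Becker and Yang \cite{BY}. That does not decide the problem above, because the Laplacian in polar coordinates contains an unbounded angular term which $H_V$ lacks.

Our use of the Jost function follows Kozhan's work \cite{Koz} on block Jacobi matrices, which builds on Damanik--Simon \cite{DS} and Geronimo--Case \cite{GC}. There the spectral density is expressed through a matrix-valued Jost function $u$ as $\sin\theta\,[u^*u]^{-1}$, up to a constant. The Jost function is followed as coefficients are added or stripped, and the resulting recursion is estimated on a contour off the spectrum, where it contracts. We use the analogous density formula for \eqref{schr}. Our contour estimates resemble that last step and do not depend on $\dim\calH$.

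There are three groups of results.

Part I (Section 3.1) gives a sufficient condition for a.c.\ spectrum of infinite multiplicity. We pair the inverse Jost function with the evolution that ignores reflections, and estimate the contribution of each point $r$ on its own contour.

Part II (Section 3.2) answers the first question in the negative. We add layers to the potential that make the inverse Jost function small. A layer first sends different energies to almost orthogonal vectors of $\calH$, and then reflects each energy separately.

Part III (Section 3.3) shows that the two parts meet, and so answers the second question for monotone bounds.

Several other ingredients are borrowed. Estimates in a shrinking neighborhood of the real axis appear in \cite{Dgreen}, where they are combined with subharmonicity. Semicontinuity through a variational principle is modeled on Killip--Simon \cite{KS}. Sparse and random constructions of singular spectrum go back to Pearson \cite{Pea} and are developed in \cite{KLS}. The layers of Part II imitate a familiar optical device, a wavelength demultiplexer followed by Bragg gratings.

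Section 2 collects the tools and Section 3 states the theorems. Sections 4, 5 and 6 contain the proofs for Parts I, II and III.

\section{Preliminaries}

In this section $\calH$ may have finite or infinite dimension. Inner products are linear in the first argument. A \textbf{potential} is a bounded, weakly measurable function $V$ from $[0,\infty)$ to the self-adjoint operators on $\calH$ such that $\|V(r)\|\to0$ as $r\to\infty$. We put $\|V\|_\infty=\sup_r\|V(r)\|$. For a.e.\ $k>0$, let $\frn(k)$ be the multiplicity of the a.c.\ part of $H_V$ at the energy $k^2$. The letter $I$ always denotes a compact interval $[k_-,k_+]\subset(0,\infty)$.

\subsection{Spectral Measures}

Let $a>0$, $f\in\calH$, and let $k$ lie in the open first quadrant. The distribution $\delta_af$ belongs to the dual of the form domain of $H_V$, so we can define
\begin{equation}\label{green}
\psi=(H_V-k^2)^{-1}\delta_af,\qquad G(k)f=\psi(a).
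\end{equation}
Here $\psi$ is the unique continuous $L^2$ function that solves \eqref{schr} away from $a$ and satisfies $\psi(0)=0$ and $\psi'(a+)-\psi'(a-)=-f$. We have
\begin{equation}\label{imG}
\imag\langle G(k)f,f\rangle=\imag (k^2)\,\|\psi\|_{L^2}^2 .
\end{equation}

Regard vectors $f_1,\dots,f_n$ as a map $\bdf:\bbC^n\to\calH$. By the spectral theorem,
\[
\bdf^*G(k)\bdf=\int\frac{d\mu(E)}{E-k^2}.
\]
The measure $\mu$ is $(E+c)^2$ times the matrix spectral measure of the vectors $(H_V+c)^{-1}\delta_af_j$, where $c=\|V\|_\infty+1$. On $(0,\infty)$ we change variables by setting $d\rho(k)=\frac{\pi}{2k}\,d\mu(k^2)$, and we write $D(k)$ for the Lebesgue density of $\rho$. If $G$ is continuous up to $(0,\infty)$, then $d\rho=D\,dk$ and $D=\imag(\bdf^*G\bdf)$.

\begin{lemma}\label{measures}
\begin{itemize}
\item[(i)] $\rank D(k)\le\frn(k)$ for a.e.\ $k>0$.
\item[(ii)] Let $n=1$. If $D=0$ a.e.\ for every pair $(a,f)$ in a dense subset of $(0,\infty)\times\calH$, then $H_V$ has no a.c.\ spectrum in $(0,\infty)$.
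\item[(iii)] Fix $a$ and $\bdf$. If $\|V_j-V\|_\infty\to0$, the corresponding measures $\rho_j$ converge vaguely to $\rho$.
\item[(iv)] Fix $V$ and $\bdf$. As $a\to\infty$, $\rho$ converges vaguely to $\bdf^*\bdf\,\frac{dk}{2k}$.
\item[(v)] For $0<y\le1$ we have $\int_I\imag\langle G(x+iy)f,f\rangle\,dx\le C\|f\|^2$, where $C$ depends only on $I$ and on an upper bound for $\|V\|_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) follows from the direct integral representation of the a.c.\ part.

(ii) If $\phi$ is orthogonal to all the vectors $(H_V+c)^{-1}\delta_af$, then the continuous function $(H_V+c)^{-1}\phi$ vanishes identically. So these vectors span a dense subspace. By assumption, the a.c.\ spectral projection of $(0,\infty)$ annihilates each of them.

For the remaining parts put $\Gamma_V(z)f=(H_V-z)^{-1}\delta_af$, with $z=k^2$. Then
\[
\Gamma_0(z)f=\tfrac{i}{2k}\big(e^{ik|r-a|}-e^{ik(r+a)}\big)f,\qquad \Gamma_V=\Gamma_0-(H_V-z)^{-1}V\Gamma_0 .
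\]
Thus, for fixed nonreal $z$, $\|\Gamma_V(z)\|$ is bounded in terms of $\|V\|_\infty$, uniformly in $a$. The resolvent identity gives
\[
G_V-G_W=-\Gamma_V(\bar z)^*(V-W)\Gamma_W(z).
\]
Hence $G_V(k)$ is continuous in $V$. Also $G_V(k)\to\frac{i}{2k}\bdone$ as $a\to\infty$, because $\|V\Gamma_0\|\to0$. Pointwise convergence of Herglotz functions implies vague convergence of their measures, which gives (iii) and (iv).

Part (v) follows from $\int(1+E^2)^{-1}d\mu=\|\Gamma_V(i)f\|^2$ and the elementary bound
\[
\int_I\imag\frac1{E-(x+iy)^2}\,dx\le \frac{C}{1+E^2}.\qedhere
\]
\end{proof}

\subsection{The Jost Function of an Eventually Free Potential}

Define the amplitudes $A(r),B(r)$ of a solution of \eqref{schr} by
\[
\psi=e^{ikr}A+e^{-ikr}B,\qquad \psi'=ik\big(e^{ikr}A-e^{-ikr}B\big).
\]
Then \eqref{schr} becomes
\begin{equation}\label{system}
\begin{pmatrix}A\\B\end{pmatrix}'=\frac1{2ik}\begin{pmatrix}V&e^{-2ikr}V\\-e^{2ikr}V&-V\end{pmatrix}\begin{pmatrix}A\\B\end{pmatrix}.
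\end{equation}
This system plays the role of the Geronimo--Case equations of \cite[Section 4.1]{Koz}. By a \textbf{transfer matrix} we mean its propagator, which equals $\bdone$ across any interval where $V=0$. For real $k\ne0$, the flux $\imag\langle\psi',\psi\rangle=k(\|A\|^2-\|B\|^2)$ is constant.

\begin{definition}
Let $V$ have compact support. The \textbf{Jost solution} $\Psi(r,k)$ is the operator solution of \eqref{schr} that equals $e^{ikr}\bdone$ for large $r$. The \textbf{Jost function} is $u(k)=\Psi(0,k)$.
\end{definition}

Both are entire in $k$. The next lemma is the counterpart of \cite[Theorem 4.6(v),(vi)]{Koz}.

\begin{lemma}\label{jost}
Let $V$ have compact support and let $k>0$.
\begin{itemize}
\item[(i)] $u(k)$ is invertible. There is a unitary $S(k)$ such that a solution of \eqref{schr} has $\psi(0)=f$ if and only if its amplitudes to the right of the support satisfy
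\begin{equation}\label{scat}
A-S(k)B=u(k)^{-1}f .
\end{equation}
\item[(ii)] The function $\psi$ in \eqref{green} continues analytically across $(0,\infty)$. For large $r$ it equals $e^{ikr}F$, and
\begin{equation}\label{density}
\imag\langle G(k)f,f\rangle=k\|F\|^2,\qquad F=-u(k)^{-1}w(0).
\end{equation}
Here $w$ is the solution of \eqref{schr} on $[0,a]$ with $w(a)=0$ and $w'(a)=f$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Constancy of the flux gives $\imag\langle\Psi'(0)x,ux\rangle=k\|x\|^2$, so $u$ is bounded below.

Let $\varphi$ be the solution with $\varphi(0)=0$ and $\varphi'(0)=x$, and let $A,B$ be its final amplitudes. Its flux is zero, so $\|A\|=\|B\|$. Evaluating the constant Wronskian $\langle\varphi',\Psi y\rangle-\langle\varphi,\Psi'y\rangle$ at $0$ and at large $r$ gives $u^*x=2ikA$. Thus $u^*x=0$ forces $A=B=0$, and then $x=0$. So $u$ is invertible, and $x\mapsto A$ is a bijection of $\calH$.

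The same argument with $-k$ shows that $x\mapsto B$ is a bijection. Hence $A=SB$ with $S$ unitary. The solutions with $\psi(0)=f$ are the functions $\Psi u^{-1}f+\varphi$, and \eqref{scat} follows.

(ii) Extend $w$ by zero to $r>a$. For $k$ near $(0,\infty)$, the function $w-\Psi u^{-1}w(0)$ is analytic in $k$. For $\imag k>0$ it has the properties that characterize $\psi$. For real $k$ its flux vanishes on $(0,a)$ and jumps by $\imag\langle\psi(a),f\rangle$ at $a$. This proves \eqref{density}.
\end{proof}

\subsection{Auxiliary Lemmas}

\begin{lemma}\label{usc}
Let $\chi\ge0$ be continuous with compact support in $(0,\infty)$. Then $\int\chi\,\tr\sqrt{D}\,dk$ is upper semicontinuous under vague convergence of nonnegative $n\times n$ matrix measures $d\rho=D\,dk+d\rho_{\rm s}$.
\end{lemma}

\begin{proof}
It suffices to show that
\[
2\int\chi\tr\sqrt D\,dk=\inf_\Theta\Big[\int\chi\tr(\Theta\,d\rho)+\int\chi\tr\Theta^{-1}dk\Big],
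\]
where $\Theta$ runs over continuous positive definite matrix functions. The inequality $\le$ follows from $2\tr\sqrt D\le\tr(\Theta D)+\tr\Theta^{-1}$.

For the converse, let $0<\veps<1$ and let $h(t)$ be the point of $[\veps,1/\veps]$ nearest to $t^{-1/2}$. Then $th(t)+1/h(t)\le2\sqrt t+\veps t+\veps$. Take $\Theta=\veps\bdone$ on a Lebesgue null set that carries $\rho_{\rm s}$, and $\Theta=h(D)$ elsewhere. The bracket then exceeds the left side by $O(\veps)$. Finally, approximate this $\Theta$, almost everywhere for $dk+d\tr\rho$, by continuous functions with values between $\veps\bdone$ and $\veps^{-1}\bdone$.
\end{proof}

\begin{lemma}\label{contour}
Let $F$ be analytic in the first quadrant and continuous up to $(0,\infty)$. Let $\chi\in C^2(\bbR)$ be supported in $I$. Then, for $0<\eta\le1$,
\[
\Big|\int\chi F\,dk\Big|\le C_\chi\Big[\int_I|F(x+i\eta)|\,dx+\int_0^\eta y\int_I|F(x+iy)|\,dx\,dy\Big].
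\]
\end{lemma}

\begin{proof}
Use the usual almost analytic extension of $\chi$. Integration by parts in $x$ gives
\[
\frac{d}{dy}\int\big(\chi(x)+iy\chi'(x)\big)F(x+iy)\,dx=y\int\chi''(x)F(x+iy)\,dx .
\]
Now integrate over $0<y<\eta$.
\end{proof}

\begin{lemma}\label{averaging}
Let $T,T^0$ be the propagators of the matrix equations $Z'=NZ$ and $Z'=N^0Z$ across $[r_0,r_1]$. Suppose $\int_{r_0}^{r_1}(\|N\|+\|N^0\|)\le C_1$. Then
\[
\|T-T^0\|\le C\sup_{r_0\le r\le r_1}\Big\|\int_{r_0}^r(N-N^0)\Big\|,
\]
where $C$ depends only on $C_1$.
\end{lemma}

\begin{proof}
Integrate by parts in $T-T^0=\int_{r_0}^{r_1} T(r_1,r)(N-N^0)(r)T^0(r,r_0)\,dr$. The two outer factors and their total variations are bounded in terms of $C_1$.
\end{proof}

\begin{lemma}\label{products}
Let $(X_j,X_j^0)$, $1\le j\le n$, be independent pairs of random operators on a Hilbert space. Suppose that every $X_j^0$ leaves a fixed subspace $\calB$ invariant. Suppose also that, for some numbers $s_j\ge0$ and $\veps>0$,
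\begin{align*}
\|X_j-\bdone\|+\|X_j^0-\bdone\|&\le C_1s_j, & \|\bbE X_j-\bdone\|+\|\bbE X_j^0-\bdone\|&\le C_1s_j^2,\\
\|(X_j-X_j^0)|_{\calB}\|&\le C_1\veps s_j, & \|\bbE(X_j-X_j^0)|_{\calB}\|&\le C_1\veps s_j^2 .
\end{align*}
Then for every unit vector $z\in\calB$,
\[
\bbE\|(X_n\cdots X_1-X_n^0\cdots X_1^0)z\|^2\le\veps^2\exp\Big(C\sum_j s_j^2\Big),
\]
where $C$ depends only on $C_1$.
\end{lemma}

\begin{proof}
Put $z_j=X_j^0\cdots X_1^0z\in\calB$ and $e_j=X_j\cdots X_1z-z_j$. Then
\[
e_j=X_je_{j-1}+(X_j-X_j^0)z_{j-1}.
\]
Write $X_j=\bdone+(X_j-\bdone)$. For fixed $e$ and fixed $z'\in\calB$ we obtain
\[
\bbE\|X_je\|^2\le(1+Cs_j^2)\|e\|^2,\qquad |\bbE\langle X_je,(X_j-X_j^0)z'\rangle|\le C\veps s_j^2\|e\|\,\|z'\|.
\]
The first bound also holds for $X_j^0$. By independence, $\bbE(\|e_j\|^2+\veps^2\|z_j\|^2)$ therefore grows by a factor of at most $1+Cs_j^2$ at step $j$. Its initial value is $\veps^2$.
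\end{proof}

\section{Main Results}

In the theorems of this section $\dim\calH=\infty$.

\subsection{Part I. Preservation of the A.C.\ Spectrum}

\begin{theorem}\label{th_direct}
Let $V$ be a potential such that
\begin{equation}\label{cond}
\int_0^\infty\|V(r)\|^2\Big(1+\int_0^r\|V(s)\|\,ds\Big)dr<\infty .
\end{equation}
Then the a.c.\ spectrum of $H_V$ has infinite multiplicity at almost every positive energy.
\end{theorem}

\begin{remarks}
1. No regularity or monotonicity of $V$ is assumed.

2. Condition \eqref{cond} holds if $\int_0^\infty r\|V(r)\|^3dr<\infty$ (see Section 6). It also holds if $\|V(\cdot)\|\in L^1$.
\end{remarks}

\subsection{Part II. Potentials Without A.C.\ Spectrum}

\begin{theorem}\label{th_point}
Let $v:[0,\infty)\to[0,\infty)$ be nonincreasing, with $\int_0^\infty r\,v(r)^3dr=\infty$. Then there is a potential $V$ with $\|V(r)\|\le v(r)$ for all $r$ such that $H_V$ has no a.c.\ spectrum.
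\end{theorem}

\begin{theorem}\label{th_Lp}
There is a potential $V$ with $\|V(\cdot)\|\in L^p(0,\infty)$ for every $p>1$ such that $H_V$ has no a.c.\ spectrum.
\end{theorem}

\begin{remarks}
1. Either theorem gives a negative answer to the $L^2$ problem of Section 1. In particular, the exceptional set of coupling constants in \cite{Dpencil} can be nonempty.

2. By Theorems \ref{th_direct} and \ref{th_Lp}, the critical exponent in the $L^p$ scale is $p=1$, rather than $p=2$ as for finite matrices.

3. In both examples $V$ is a finite matrix on each bounded interval, and $\sigma_{\rm ess}(H_V)=[0,\infty)$.
\end{remarks}

\subsection{Part III. The Exact Rate of Decay}

\begin{theorem}\label{th_iff}
Let $v:[0,\infty)\to[0,\infty)$ be nonincreasing. The following are equivalent:
\begin{itemize}
\item[(I)] For every potential with $\|V(r)\|\le v(r)$, the a.c.\ spectrum of $H_V$ has infinite multiplicity at almost every positive energy.
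\item[(II)] For every potential with $\|V(r)\|\le v(r)$, the a.c.\ spectrum of $H_V$ is nonempty.
\item[(III)] $\int_0^\infty r\,v(r)^3\,dr<\infty$.
\end{itemize}
\end{theorem}

\begin{remarks}
1. For $v(r)=(1+r)^{-\gamma}$, condition (III) means $\gamma>2/3$. For $v(r)=(1+r)^{-2/3}\log^{-s}(2+r)$ with $s\ge0$, it means $s>1/3$.

2. The exponent has a simple heuristic explanation. A potential of size $\lambda$ on an interval of length $r$ can separate energy bands of width $(\lambda r)^{-1}$. Reflecting one such band requires $\lambda^2r\gtrsim(\lambda r)^{-1}$. The operator norm takes a maximum over the bands rather than a sum, so all bands can be reflected once $\lambda^3r^2\gtrsim1$.
\end{remarks}

\section{Preservation of the A.C.\ Spectrum}

Let $V$ satisfy \eqref{cond} and write $v(r)=\|V(r)\|$. Fix $I$ and a nonnegative $\chi\in C^2(\bbR)$ supported in $I$. In this section $C$ depends only on $I$, $\chi$ and $\|V\|_\infty$.

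Put $c_0=2/k_-^2$, and take $a$ so large that $c_0v\le1$ on $[a,\infty)$. Define
\[
m(r)=1+\int_a^rv(s)\,ds,\qquad \calE_a=\int_a^\infty v(r)^2m(r)\,dr .
\]
By \eqref{cond}, $\calE_a\to0$ as $a\to\infty$.

\subsection{Estimates for the truncated potential}

Let $R>a$ and $V_R=V\,1_{[0,R]}$. For a unit vector $f$, let $\psi$ and $G_R$ be given by \eqref{green} for $V_R$. On $[a,R]$, with $\psi'(a)$ meaning $\psi'(a+)$, define $A$ and $\beta$ by
\[
A+\beta=e^{-ik(r-a)}\psi,\qquad ik(A-\beta)=e^{-ik(r-a)}\psi' .
\]
These are analytic in $k$ in the first quadrant and continuous up to $(0,\infty)$. System \eqref{system} takes the form
\begin{equation}\label{Abeta}
A'=\frac{1}{2ik}V(A+\beta),\qquad \beta'=-2ik\beta-\frac1{2ik}V(A+\beta),
\end{equation}
with $\beta(R)=0$ and $A(a)+\beta(a)=G_R(k)f$. For $\imag k>0$, the term $-2ik\beta$ contracts $\beta$ as $r$ decreases. This gives the following bound.

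\begin{lemma}\label{beta}
For $a\le r\le R$ and $0<y\le1/m(r)$,
\[
\int_I\|\beta(r,x+iy)\|\,dx\le C\omega(r,y),\qquad \omega(r,y)=\Big(\frac1y\int_r^\infty e^{-y(s-r)}v(s)^2ds\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $k=x+iy$ with $x\in I$, and put $\Phi=\|A\|^2-\|\beta\|^2$. Note that $\|A+\beta\|^2\le2\Phi+4\|\beta\|^2$. By \eqref{Abeta} and $c_0v\le1$,
\[
\Phi'=-\frac{y}{|k|^2}\langle V(A+\beta),A+\beta\rangle-4y\|\beta\|^2\le c_0yv\,\Phi-2y\|\beta\|^2 .
\]
With $h(s)=e^{-c_0y(m(s)-1)}$, this says $(h\Phi)'\le-2yh\|\beta\|^2$. Since $\Phi(R)\ge0$, we obtain
\begin{equation}\label{apriori}
0\le h\Phi\le\Phi(a)\ \text{ on }[a,R],\qquad 2y\int_a^Rh\|\beta\|^2ds\le\Phi(a).
\end{equation}

We next bound $\Phi(a)$. Integration by parts gives
\[
\Phi(a)=\real\frac{\langle\psi'(a),\psi(a)\rangle}{ik}=\frac{y}{|k|^2}\int_a^\infty\big(\|\psi'\|^2+|k|^2\|\psi\|^2+\langle V_R\psi,\psi\rangle\big)ds .
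\]
On $(a,\infty)$ we have $\|\psi''\|\le C\|\psi\|$. By interpolation, $\int_a^\infty\|\psi'\|^2\le C\int_a^\infty\|\psi\|^2$. So \eqref{imG} yields $\Phi(a)\le C\imag\langle G_R(k)f,f\rangle$, and Lemma \ref{measures}(v) gives
\begin{equation}\label{fluxavg}
\int_I\Phi(a,x+iy)\,dx\le C .
\end{equation}

Solving the second equation in \eqref{Abeta} backward from $R$, we get
\[
\beta(r)=\frac1{2ik}\int_r^Re^{2ik(s-r)}V(s)\big(A(s)+\beta(s)\big)ds .
\]
By the Cauchy--Schwarz inequality,
\[
\|\beta(r)\|^2\le C\,y\,\omega(r,y)^2\int_r^Re^{-3y(s-r)}\big(2\Phi+4\|\beta\|^2\big)ds .
\]
For $s\ge r$ we have $h(s)\ge h(r)e^{-y(s-r)}\ge e^{-c_0}e^{-y(s-r)}$. Thus \eqref{apriori} bounds the last integral by $3e^{c_0}\Phi(a)/y$. Hence $\|\beta(r)\|^2\le C\omega(r,y)^2\Phi(a)$, and \eqref{fluxavg} completes the proof.
\end{proof}

Let $U(r,k)$ solve $U'=\frac1{2ik}VU$ with $U(a,k)=\bdone$. It is invertible, analytic in $k\ne0$, and unitary for real $k$. For $k=x+iy$ and $\xi\in\calH$,
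\[
\frac{d}{dr}\|U\xi\|^2=-\frac{y}{|k|^{2}}\langle VU\xi,U\xi\rangle .
\]
It follows that
\begin{equation}\label{Ubound}
\|U(r,x+iy)^{-1}\|\le C\qquad\text{for } x\in I,\quad 0\le y\le1/m(r).
\end{equation}

\begin{lemma}\label{pairing}
Uniformly in $R$ and in the unit vector $f$,
\[
\Big|\int\chi(k)\,\big\langle U(R,k)^{-1}A(R,k)-G_R(k)f,\,f\big\rangle\,dk\Big|\le \delta_a:=C\big(\calE_a+\calE_a^{1/2}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{Abeta}, $(U^{-1}A)'=\frac1{2ik}U^{-1}V\beta$. Therefore
\[
U(R)^{-1}A(R)-G_Rf=-\beta(a)+\frac1{2ik}\int_a^RU(r)^{-1}V(r)\beta(r)\,dr .
\]
Note that $\omega(r,y)\le y^{-1/2}\calE_a^{1/2}$. Lemma \ref{contour} with $\eta=1$ and Lemma \ref{beta} show that the term $\beta(a)$ contributes at most $C\calE_a^{1/2}$.

In the other term, interchange the integrations in $k$ and $r$. For each $r$ apply Lemma \ref{contour} with $\eta=1/m(r)$. By Lemma \ref{beta} and \eqref{Ubound}, the contribution is at most
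\[
C\int_a^\infty v(r)\Big[\omega\big(r,1/m(r)\big)+m(r)^{-3/2}\calE_a^{1/2}\Big]dr .
\]
Since $m'=v$, we have $\int_a^\infty v\,m^{-3/2}dr\le2$. Since $m$ is nondecreasing,
\[
\int_a^\infty\frac{\omega(r,1/m(r))^2}{m(r)}\,dr\le\int_a^\infty v(s)^2\int_a^se^{-(s-r)/m(s)}\,dr\,ds\le\calE_a .
\]
The Cauchy--Schwarz inequality now gives $\int_a^\infty v(r)\,\omega(r,1/m(r))\,dr\le\calE_a$.
\end{proof}

\subsection{Proof of Theorem \ref{th_direct}}

Take orthonormal vectors $f_1,\dots,f_n$. Let $\rho_R,D_R$ and $\rho,D$ be the corresponding measures and densities for $V_R$ and $V$. For $k>0$, let $\mathbf A(k):\bbC^n\to\calH$ have as its columns the vectors $A(R,k)$ that belong to $f_1,\dots,f_n$.

By Lemma \ref{jost}(ii), $d\rho_R=D_R\,dk$ and $D_R=k\mathbf A^*\mathbf A$. Since $U$ is unitary,
\[
|\tr(\bdf^*U(R,k)^{-1}\mathbf A)|\le\tr\sqrt{\mathbf A^*\mathbf A}=k^{-1/2}\tr\sqrt{D_R}.
\]
Sum Lemma \ref{pairing} over the $f_j$ and take imaginary parts. This gives
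\[
\int\chi\,d\tr\rho_R\le\int\chi k^{-1/2}\tr\sqrt{D_R}\,dk+n\delta_a .
\]
Let $R\to\infty$. By Lemmas \ref{measures}(iii) and \ref{usc}, the same inequality holds for $\rho$ and $D$. By Lemma \ref{measures}(i), $(\tr\sqrt D)^2\le\min(\frn,n)\tr D$. Hence
\[
\int\chi\,d\tr\rho\le\Big(\int\chi\,\frac{\min(\frn(k),n)}{k}\,dk\Big)^{1/2}\Big(\int\chi\,d\tr\rho\Big)^{1/2}+n\delta_a .
\]
Now let $a\to\infty$. Then $\delta_a\to0$, and $\int\chi\,d\tr\rho\to n\int\chi\,\frac{dk}{2k}$ by Lemma \ref{measures}(iv). We conclude that
\[
\int\chi\,\frac{\min(\frn(k),n)}{k}\,dk\ge\frac n2\int\chi\,\frac{dk}{k}.
\]
Since $I$ and $\chi$ are arbitrary, $\frn(k)\ge n/2$ for a.e.\ $k>0$. This holds for every $n$. \qed

\section{Construction of the Potentials}

Let $\calK=L^2(\bbR,dp)$. Define self-adjoint operators on $\calK$ by
\[
(Ph)(p)=p\,1_{[-1,1]}(p)\,h(p),\qquad (Jh)(p)=h(-p),\qquad Y=\Big|-i\frac{d}{dp}\Big| .
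\]
Fix an even unit vector $g\in C_c^\infty(-1,1)$. Then $JP=-PJ$, $JY=YJ$ and $Jg=g$. Taking Fourier transforms and using $\big||y|-t\big|\le|y\mp t|$, we get
\begin{equation}\label{local}
\|(Y-t)e^{\pm itP}g\|\le\|g'\|,\qquad t\ge0 .
\end{equation}
Put $\calB=\bbC^2\otimes g\subset\calK^2$. In Sections 5.1--5.3 we fix $I$ and take $k\in I$. The constants $C,c>0$ depend only on $I$ and $g$.

\subsection{Prisms and gratings}

For $M\ge1$ define the unitary operator
\[
\calU=\diag(e^{-itP},e^{itP})\ \text{ on }\calK^2,\qquad t=\frac{M}{2k}.
\]
A \textbf{prism} is the constant potential $\lambda'P$ or $-\lambda'P$ on an interval of length $M/\lambda'$, where $0<\lambda'\le k_-^2/2$.

\begin{lemma}\label{prism}
The transfer matrix across the prism $\pm\lambda'P$ is $\calU^{\pm1}+O(\lambda'M)$.
\end{lemma}

\begin{proof}
By the spectral theorem it suffices to consider a constant scalar potential $w$ with $|w|\le\lambda'$, on an interval of length $\ell=M/\lambda'$. The solutions are $e^{\pm ik_wr}$, where
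\[
k_w=\sqrt{k^2-w}=k-\frac w{2k}+O(\lambda'^2).
\]
At each end of the interval, the change of basis between free waves and these solutions is $\bdone+O(\lambda')$. So the transfer matrix is $\diag(e^{i(k_w-k)\ell},e^{-i(k_w-k)\ell})+O(\lambda')$. It remains to note that $\lambda'^2\ell=\lambda'M$.
\end{proof}

For $y\ge0$, let $\kappa(y)$ be the point of $I$ nearest to $M/(2y)$, with $\kappa(0)=k_+$. Then $\kappa(t)=k$, and $\kappa$ has Lipschitz constant at most $2k_+^2/M$. By \eqref{local},
\begin{equation}\label{tuned}
\|(\kappa(Y)-k)e^{\pm itP}g\|\le C/M .
\end{equation}
So, after a prism, the fixed operator $\kappa(Y)$ acts on a wave approximately as multiplication by its own wave number.

A \textbf{grating} of length $L$, amplitude $\lambda>0$ and phase $\theta$ is the potential
\[
2\lambda\cos\big(2\kappa(Y)(r-r_0)+\theta\big)J,\qquad r_0\le r\le r_0+L .
\]
We take $\theta$ uniformly distributed in $[0,2\pi)$. Put $s=\lambda L$ and $\zeta=-ie^{i(\theta-2kr_0)}$, and define
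\begin{equation}\label{ideal}
X^0=\begin{pmatrix}\cosh\frac{s}{2k}&\zeta\sinh\frac s{2k}\,J\\[2pt] \bar\zeta\sinh\frac s{2k}\,J&\cosh\frac s{2k}\end{pmatrix}.
\end{equation}
This operator leaves $\calB$ invariant. It commutes with $\calU$, because $e^{itP}Je^{itP}=J$.

\begin{lemma}\label{grating}
Let $T$ be the transfer matrix across a grating with $s\le1$, and let $X=\calU^{-1}T\calU$. Then $(X,X^0)$ satisfies the four bounds of Lemma \ref{products}, with $s_j=s$, $\veps=L/M+1/L$, and $C_1$ depending only on $I$ and $g$.
\end{lemma}

\begin{proof}
Consider first the scalar potential $2w\cos(2\kappa(r-r_0)+\theta)$, where $\kappa\in I$ and $w$ is complex with $|w|\le1/L$. Let $N$ be its coefficient matrix in \eqref{system}, and put
\[
N^0=\frac{w}{2k}\begin{pmatrix}0&\zeta\\ \bar\zeta&0\end{pmatrix}.
\]
Denote the propagators across $[r_0,r_0+L]$ by $T(w)$ and $T^0(w)$.

If $\kappa=k$, the entries of $N-N^0$ are combinations of $e^{\pm2ikr}$ and $e^{\pm4ikr}$ with coefficients $O(|w|)$. Changing $\kappa$ changes $N$ by $O(|w|L|\kappa-k|)$. Lemma \ref{averaging} therefore gives
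\[
\|T(w)-T^0(w)\|\le Ce(\kappa),\qquad e(\kappa)=L|\kappa-k|+1/L .
\]

The difference $T-T^0$ is analytic in $w$ and vanishes at $0$. By the Schwarz lemma, its norm is at most $Ce(\kappa)|w|L$. The norm of its even part in $w$ is at most $Ce(\kappa)|w|^2L^2$. Replacing $\theta$ by $\theta+\pi$ has the same effect as replacing $w$ by $-w$, so only the even part contributes to the expectation. Thus
\begin{equation}\label{scalar}
\|T-T^0\|\le Ce(\kappa)|w|L,\qquad\|\bbE(T-T^0)\|\le Ce(\kappa)|w|^2L^2 .
\end{equation}
The same argument applies to the bounded functions $T-\bdone$ and $T^0-\bdone$. It gives these two bounds with $1$ in place of $e(\kappa)$.

Now substitute the commuting operators $\kappa(Y)$ and $\lambda J$ for $\kappa$ and $w$. Then $T(w)$ becomes the transfer matrix of the grating, and $T^0(w)$ becomes $X^0$. The first two bounds of Lemma \ref{products} follow. For $z\in\calB$, we have $X-X^0=\calU^{-1}(T-X^0)\calU$, and \eqref{tuned} gives
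\[
\|e(\kappa(Y))\,\calU z\|\le C(L/M+1/L)\|z\| .
\]
Together with \eqref{scalar}, this proves the other two bounds.
\end{proof}

\subsection{Mirrors}

\begin{definition}
Let $0<\veps\le\min(1,k_-^2/2)$. A \textbf{stage} with parameters $M,\lambda',\lambda,n$ consists of the following pieces, placed consecutively:
\begin{itemize}
\item the prism $\lambda'P$;
\item $n$ gratings of length $L=\veps M$ and amplitude $\lambda$;
\item the prism $-\lambda'P$.
\end{itemize}
An \textbf{$\veps$-mirror} is a potential $W$ on $\calK$ made of finitely many stages on disjoint intervals, and zero elsewhere, such that
\[
M\ge\veps^{-2}\ \text{ and }\ \lambda L\le1\ \text{ in each stage},\qquad \sum_{\rm stages}\lambda'M\le\veps .
\]
All its phases are independent. Its \textbf{strength} is $K=\sum_{\rm stages}n(\lambda L)^2$.
\end{definition}

On $\calB$ a mirror acts almost like a scalar random medium.

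\begin{lemma}\label{mirror}
Let $T$ be the transfer matrix across an $\veps$-mirror of strength $K$. There is a random scalar matrix
\[
T^0=\begin{pmatrix}\bar\fra&\bar\frb\\ \frb&\fra\end{pmatrix},\qquad|\fra|^2-|\frb|^2=1,
\]
depending continuously on $k$ and the phases, with the following properties.
\begin{itemize}
\item[(i)] The quantity $\Delta=\sup_{\xi\in\bbC^2,\,|\xi|=1}\|T(\xi\otimes g)-(T^0\xi)\otimes g\|$ satisfies $\bbE\Delta^2\le C\veps^2e^{CK}$.
\item[(ii)] $\bbE|\fra|^4\le e^{CK}$, and $\bbE|\fra+\frb\zeta_0|^{-1}\le e^{-cK}$ for every fixed $\zeta_0$ with $|\zeta_0|=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T^0$ be the ordered product, over all gratings, of the restrictions of \eqref{ideal} to $\calB$.

(i) Write the transfer matrix of a stage as
\[
T_-T_n\cdots T_1T_+=(T_-\calU)\,(\calU^{-1}T_n\calU)\cdots(\calU^{-1}T_1\calU)\,(\calU^{-1}T_+),
\]
where $T_\pm$ belong to the prisms. Since $L/M+1/L\le2\veps$, Lemma \ref{grating} shows that the middle factors satisfy the hypotheses of Lemma \ref{products}.

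By Lemma \ref{prism}, the two outer factors are $\bdone+O(\lambda'M)$. They satisfy the same hypotheses with $X_j^0=\bdone$ and $s_j^2=\lambda'M/\veps\le1$. Over the whole mirror, $\sum s_j^2\le K+2$. Now apply Lemma \ref{products} to an orthonormal basis of $\calB$.

(ii) The number $\fra+\frb\zeta_0$ is the second component of $T^0(\zeta_0,1)^{t}$. Each factor of $T^0$ preserves the set $\{|\xi_1|=|\xi_2|\}$. On this set it multiplies $\xi_2$ by
\[
\cosh\tau+\bar\zeta\,(\xi_1/\xi_2)\sinh\tau,\qquad\tau=s/(2k).
\]
The $\zeta$'s are independent and uniform on the circle. Hence, for real $q$,
\[
\bbE|\fra+\frb\zeta_0|^q=\prod_{\rm gratings}m_q(\tau),\qquad m_q(\tau)=\int_0^{2\pi}|\cosh\tau+e^{i\phi}\sinh\tau|^q\frac{d\phi}{2\pi}.
\]
Taylor expansion gives $m_q(\tau)=1+\frac14q(q+2)\tau^2+O(\tau^4)$. Also $m_{-2}\equiv1$, since its integrand is a Poisson kernel. So $m_{-1}(\tau)<1$ for $\tau\ne0$, by the Cauchy--Schwarz inequality.

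For $0\le\tau\le1/(2k_-)$ it follows that $m_{-1}(\tau)\le e^{-c\tau^2}$ and $m_4(\tau)\le e^{C\tau^2}$. Finally, $\sum\tau^2=K/(4k^2)$ and $2\fra=(\fra+\frb)+(\fra-\frb)$.
\end{proof}

\subsection{The Jost function after adding a mirror}

Let $V_0$ be a compactly supported potential on a space $\calH_0$ of finite dimension $l$. Identify $\calH_0$ with $\calH_0\otimes g\subset\calH_0\otimes\calK$, and extend $V_0$ by zero on the orthogonal complement.

\begin{proposition}\label{step}
For every $\delta>0$ there are $K_0\ge1$ and $\veps>0$ with the following property. Let $W$ be any $\veps$-mirror that lies to the right of the support of $V_0$ and has strength in $[K_0,K_0+1]$. Then one can choose its phases, and a finite rank orthogonal projection $\Pi$ with $\Pi g=g$ and $\rank\Pi\ge2$, so that the Jost function $u$ of $V_0+\bdone\otimes\Pi W\Pi$ satisfies
\[
\int_I\big\|u(k)^{-1}|_{\calH_0}\big\|\,dk<\delta .
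\]
\end{proposition}

\begin{proof}
Let $u_0$ and $S_0$ be the operators of Lemma \ref{jost} for $V_0$ on $\calH_0$. With $\fra,\frb$ from Lemma \ref{mirror}, put $Q=(\fra+\frb S_0)^{-1}$. Then
\[
\|Q\|\le(|\fra|-|\frb|)^{-1}\le2|\fra| .
\]
The unitary $S_0$ has at most $l$ eigenvalues, and they are not random. So Lemma \ref{mirror}(ii) gives $\bbE\|Q\|\le le^{-cK}$.

Let $f\in\calH_0$ and $F=u_0^{-1}f$. Consider the solution whose amplitudes just before the mirror are
\[
(A,B)=(\fra QF,\,-\frb QF)\in\calH_0\oplus\calH_0 .
\]
Since $A-S_0B=F$, formula \eqref{scat} shows that $\psi(0)=f$. The matrix $T^0$ maps this pair to $(QF,0)$.

Let $\Delta_\Pi$ be defined like $\Delta$, but with the transfer matrix of $\Pi W\Pi$ in place of $T$. Tensoring with the identity on $\calH_0$ does not change operator norms. So the true amplitudes after the mirror differ from $(QF,0)$ by at most $\sqrt2\,|\fra|\,\Delta_\Pi\|QF\|$. Applying \eqref{scat} to the new potential, we get $\|u^{-1}f\|\le(1+2|\fra|\Delta_\Pi)\|QF\|$. Therefore
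\begin{equation}\label{newjost}
\big\|u^{-1}|_{\calH_0}\big\|\le\|u_0^{-1}\|\,\big(\|Q\|+4|\fra|^2\Delta_\Pi\big).
\end{equation}

Take $\Pi=\bdone$ for the moment. By Lemma \ref{mirror} and the Cauchy--Schwarz inequality, the integral over $I$ of the right side of \eqref{newjost} has expectation at most
\[
|I|\,\max_I\|u_0^{-1}\|\,\big(le^{-cK}+C\veps e^{CK}\big).
\]
Choose first $K_0$ and then $\veps$ so that this is less than $\delta$ for all $K\in[K_0,K_0+1]$. Fix phases for which the integral is less than $\delta$.

Now let $\Pi\to\bdone$ strongly through finite rank projections that fix $g$. By the Dyson series for \eqref{system}, the transfer matrices converge strongly and are bounded uniformly on $I$. Hence $\Delta_\Pi\to\Delta$ boundedly on $I$, and the strict inequality persists for some $\Pi$.
\end{proof}

\subsection{Proof of Theorems \ref{th_point} and \ref{th_Lp}}

We first show that mirrors of any strength fit under the required bounds.

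\begin{lemma}\label{fit}
Let $I$, $\veps$, $K_0\ge1$, $r_*$ and $\delta>0$ be given.
\begin{itemize}
\item[(i)] If $v$ is as in Theorem \ref{th_point}, there is an $\veps$-mirror in $[r_*,\infty)$, with strength in $[K_0,K_0+1]$, such that $\|W(r)\|\le\min(v(r),\delta)$.
\item[(ii)] If $p>1$, there is an $\veps$-mirror in $[r_*,\infty)$, with strength in $[K_0,K_0+1]$, such that $\|W\|_\infty\le\delta$ and $\int\|W(r)\|^pdr\le\delta$.
\end{itemize}
These bounds hold for all values of the phases.
\end{lemma}

\begin{proof}
(i) Put
\[
r_j=2^j,\qquad\lambda_j=\tfrac12\min\big(v(2r_j),r_j^{-2/3}\big),\qquad b_j=r_j^{2/3}\lambda_j .
\]
By monotonicity, $\sum r_j^2v(2r_j)^3=\infty$. Hence $\sum b_j^3=\infty$. The sum still diverges if we keep only those $j$ with $b_j\ge1/j$ and $j\ge j_0$.

For each such $j$, place in $[r_j,2r_j]$ a stage with
\[
\lambda'=\lambda=\lambda_j,\qquad M=\lambda_jr_j/3,\qquad n=\lfloor r_j/(3L)\rfloor .
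\]
Each prism has length $r_j/3$, so the stage fits. Its norm is at most $2\lambda_j\le\min(v(r),r_j^{-2/3})$. Moreover,
\[
M\ge r_j^{1/3}/(3j),\qquad \lambda L\le\lambda'M\le r_j^{-1/3}.
\]
So all the conditions on an $\veps$-mirror, and the required bounds, hold if $j_0$ is large.

The strength of this stage is
\[
n\lambda_j^2L^2\ge\tfrac16r_j\lambda_j^2L=\tfrac1{18}\veps b_j^3,
\]
and these numbers have infinite sum. Each grating adds at most $1$ to the strength. Stop adding gratings when the strength first reaches $K_0$, and close the last stage with its second prism.

(ii) Use a single stage with $\lambda=1/L$ and $n=\lceil K_0\rceil$. Then
\[
\int\|W(r)\|^pdr\le2^pnL^{1-p}+2M\lambda'^{\,p-1}.
\]
Take $M$ large, and then $\lambda'$ small.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th_point} and \ref{th_Lp}]
Let $\calH=\ell^2(\mathbb N)$. We construct compactly supported potentials $V_j$ that act on the span $\calH_j$ of the first $l_j$ basis vectors and vanish on its orthogonal complement. We also construct numbers $\delta_j>0$ and finite sets $\calN_j$. Start with $l_0=1$, $V_0=0$, $\delta_0=1$ and $\calN_0=\varnothing$.

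At step $j\ge1$, let $I_j=[1/(j+1),j+1]$. Choose a continuous function $0\le\chi_j\le1$ that is supported in $I_j$ and equals $1$ on $[1/j,j]$. Let $\calN_j\supseteq\calN_{j-1}$ be a finite $1/j$-net in
\[
(0,j]\times\{f\in\calH_{j-1}:\|f\|\le j\}.
\]
For $(a,f)\in\calN_j$ and $k\in I_j$, the vector $w(0)$ of \eqref{density}, computed for $V_{j-1}$, lies in $\calH_{j-1}$. It is bounded by a constant $C_j$. It does not change if we modify the potential to the right of $j$.

Apply Proposition \ref{step} to $V_{j-1}$ and $I_j$, with $\delta=(jC_j\sqrt{j+1})^{-1}$. Use a mirror $W_j$ from Lemma \ref{fit} that lies to the right of $j$ and of all earlier mirrors, and satisfies $\|W_j\|_\infty\le\delta_{j-1}$. For Theorem \ref{th_point}, require also that $\|W_j(r)\|\le v(r)$. For Theorem \ref{th_Lp}, require instead that $\int\|W_j(r)\|^{1+1/j}dr\le2^{-j}$.

Let $\Pi_j$ be the resulting projection, and put $l_j=l_{j-1}\rank\Pi_j$. Identify $\calH_{j-1}\otimes\Pi_j\calK$ with $\calH_j$ by a unitary that sends $f\otimes g$ to $f$. Set
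\[
V_j=V_{j-1}+\bdone\otimes\Pi_jW_j\Pi_j .
\]
By \eqref{density}, the scalar densities for $V_j$ satisfy
\begin{equation}\label{small}
\int\chi_j\sqrt{D}\,dk<\frac1j\qquad\text{for all }(a,f)\in\calN_j .
\end{equation}
By Lemmas \ref{measures}(iii) and \ref{usc}, this is an open condition on the potential. So there is $0<\delta_j\le\min(\delta_{j-1},1/j)$ such that \eqref{small} holds for every potential $\widetilde V$ with $\|\widetilde V-V_j\|_\infty\le\delta_j$. This completes step $j$.

The mirrors have disjoint supports. Hence $V=\lim V_j$ is a potential, and $\|V-V_j\|_\infty\le\delta_j$ for all $j$. In the first case $\|V(r)\|\le v(r)$. In the second case $\|V\|_\infty\le1$, so $\|V(\cdot)\|\in L^p$ for every $p>1$.

The potential $V$ satisfies \eqref{small} for every $j$. Thus $D=0$ a.e.\ for every pair $(a,f)\in\bigcup_j\calN_j$. Since $l_j\to\infty$, this set is dense in $(0,\infty)\times\calH$. By Lemma \ref{measures}(ii), $H_V$ has no a.c.\ spectrum in $(0,\infty)$.

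Finally, each $V_j$ is a bounded, compactly supported, finite matrix function. So $V$, being their uniform limit, is a relatively compact perturbation of $-d^2/dr^2$. Therefore $\sigma_{\rm ess}(H_V)=[0,\infty)$, and the negative spectrum is discrete.
\end{proof}

\section{The Exact Rate of Decay}

\begin{proof}[Proof of Theorem \ref{th_iff}]
(I)$\Rightarrow$(II) is trivial, and (II)$\Rightarrow$(III) is Theorem \ref{th_point}.

(III)$\Rightarrow$(I) Let $v\ge0$ be any bounded measurable function with $\int_0^\infty rv^3dr<\infty$. Put $\bar v(r)=r^{-1}\int_0^rv$. The weighted Hardy inequality states that $\int_0^\infty r\bar v^3dr\le27\int_0^\infty rv^3dr$. By H\"older's inequality,
\[
\int_0^\infty v(r)^2\int_0^rv(s)\,ds\,dr\le\Big(\int_0^\infty rv^3dr\Big)^{2/3}\Big(\int_0^\infty r\bar v^3dr\Big)^{1/3}\le3\int_0^\infty rv^3dr .
\]
Similarly,
\[
\int_1^\infty v^2dr\le\Big(\int_1^\infty rv^3dr\Big)^{2/3}\Big(\int_1^\infty r^{-2}dr\Big)^{1/3}<\infty .
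\]
So every potential with $\|V(r)\|\le v(r)$ satisfies \eqref{cond}, and Theorem \ref{th_direct} gives (I).
\end{proof}

\end{document}
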